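# A Tight Bound for the Grid-Minor Theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every graph of treewidth $k$ has a grid minor of side $\Omega(\sqrt{k/\log k})$. The treewidth needed to force a $g\times g$ grid is therefore $\Theta(g^2\log g)$, as Robertson, Seymour and Thomas suggested in 1994. The best previous upper bound was $g^6\operatorname{polylog} g$. We also show that a graph has a polynomially larger grid minor unless it has an expander minor of size close to its treewidth.

## 1 Introduction

Let $f(g)$ be the least integer such that every graph of treewidth at least $f(g)$ has the $g\times g$ grid as a minor. Robertson and Seymour [RS86] proved that $f(g)$ is finite. Robertson, Seymour and Thomas [RST94] showed that $f(g)=\Omega(g^2\log g)$ and suggested that this is the right order. We confirm this.

**Theorem 1.1.** *There is a constant $C$ such that, for all $g\ge2$, every graph of treewidth at least $Cg^2\log g$ has the $g\times g$ grid as a minor. Hence $f(g)=\Theta(g^2\log g)$.*

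The *area* of a square grid is its number of vertices. A graph is *$t$-universal* if every subcubic graph on at most $t$ vertices is a minor of it. The first half of the proof establishes a tradeoff between these two quantities.

**Theorem 1.2.** *There are constants $\gamma_0>0$ and $C$ such that, for large $k$ and $\log^Ck\le\sigma\le k$, every graph of treewidth at least $k$ is $(k/\sigma)$-universal or has a grid minor of area $k\sigma^{\gamma_0}$.*

Our proofs are existential, and we do not optimize constants.

**Motivation and earlier work.** For many years the known bounds on $f$ were exponential. Chekuri and Chuzhoy [CC13] avoided them in several applications by splitting a graph into many subgraphs of large treewidth. They then proved the first polynomial bound, with exponent 98 [CC16]. The exponent was lowered to 36 and 19 by Chuzhoy [Chu16], and to 9 by Chuzhoy and Tan [CT21]. Exponents 8 and 6 were announced in 2026 [B+26, Haj26]. For graphs excluding a minor $H$, Demaine and Hajiaghayi [DH08] proved a linear relation between treewidth and grid size. Gorsky, Stamoulis, Thilikos and Wiederrecht [GSTW25] bounded its coefficient linearly in the genus of $H$.

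**Overview of techniques.** We build a large grid from small ones. If the small grids have side $c$, then a grid of area $k$ needs about $k/c$ connecting paths. We show that when much larger grids are scarce, the graph can supply polynomially more than $k/c$ such paths. This gain originates in a lemma about surfaces. A random coloring argument carries it to the whole graph and gives Theorem 1.2.

The gain pays for every loss of the form $c^{\varepsilon}$, so only $c\le\operatorname{polylog}k$ remains. In this range each connecting path may cost just one factor of $\log k$. We achieve this for the paths inside pieces of polylogarithmic size. The paths between pieces are few, and can be routed wastefully.

**Related techniques.** We use the following ideas from earlier work.

- Contracted graphs, and the potential that controls them, come from [CC13, CC16].
- Giving each round of the cut-matching game its own random subgraph is due to Rao and Zhou [RZ10].
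- Lemma 2.3 is the argument of [PRS94]; see also [KN21], which treats expanders.
- Lemma 3.2 is related to the treatment of vortices in [GSTW25], and Lemma 3.3 is a container argument.
- Minor models of logarithmic size were used in [Mon15, CHJR19].
- The distance potential in Lemma 4.4 is adapted from [HRG22].

**Organization.** Sections 3 and 4 prove Theorems 1.2 and 1.1, respectively. Section 5 gives applications. The lemmas of Section 2 are proved in the Appendix.

## 2 Preliminaries and Notation

An *$n$-grid* is a minor model of the $n\times n$ grid. The letter $C$ denotes a sufficiently large constant, not always the same one. We omit floors. Many statements have a parameter $\Lambda$. Unless stated otherwise, $\Lambda$ is at least $C$, at least the maximum degree of $G$, and at least the logarithm of the terminal weights and model sizes involved. Exponents in $\Lambda^{O(1)}$ are absolute.

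**Linked sets and expansion.** Let $\partial A$ be the set of edges leaving $A$. A vertex weighting $w$ is *$\alpha$-linked* if $|\partial A|\ge\alpha\min\{w(A),w(\bar A)\}$ for all $A$. We regard a vertex set as a weighting, and an edge set as the multiset of its ends.

In a *weighted graph*, each vertex has a *volume* $d(v)\ge1$, which is at least its weighted degree. The graph is an *$(\eta,V)$-expander* if every set of volume at most $V$ has boundary at least $\eta$ times its volume. It is *$(\alpha,V)$-sparse* if every such set spans at most $\alpha$ times its volume. The random walk leaves $v$ along $e$ with probability $w(e)/2d(v)$, and otherwise stays. Its transition probabilities are $p_t(u,v)$.

We use the following known facts.

* **(F1)** A $1/\Lambda$-linked set $T$ forces treewidth $|T|/\Lambda^{O(1)}-1$ [CC13]. A graph of treewidth $k$ has a node-well-linked, hence 1-linked, set of size $\Omega(k)$. It has an $\Omega(k^{1/10})$-grid [CT21]. It has a subcubic topological minor with $k^{O(1)}$ vertices and treewidth $k/\operatorname{polylog}k$ [CC15].
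* **(F2)** If $w$ is $\alpha$-linked and $z$ edges are deleted, then discarding vertices of weight $O(z/\alpha)$ leaves an $\Omega(\alpha)$-linked weighting. For any integral $w$, one can delete at most $\theta w(V(G))$ edges so that each resulting piece, of weight $x$, is $\Omega(\theta/\log^2(2+x))$-linked. Both statements follow by repeatedly cutting along violated cuts.
* **(F3)** If $n$ vertices are pairwise $\lambda$-edge-connected, then cuts of value at most $j\lambda$ induce at most $n^{O(j)}$ bipartitions of them. This is Karger's cut-counting theorem combined with splitting-off; see [FHHP11].
* **(F4)** The Chernoff bounds hold, with exponent divided by $b$, for indicators determined by independent variables that each affect at most $b$ of them [GLSS15].
* **(F5)** In an $(\eta,V)$-expander, start a walk in a set of volume $x$, proportionally to volume. After $t$ steps it lies in a given set of volume $y$ with probability at most $y/V+\sqrt{y/x}\,e^{-\eta^2t/8}$ [LS90, KL12].
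* **(F6)** One can choose $O(\log^2n)$ bisections of an $n$-set adaptively so that any perfect matchings across them form a graph of edge expansion $\Omega(1)$ [KRV09].

**Networks.** Fix a linked set $T$ of terminals. A vertex set is *admissible* if it contains at most half of $T$. A *cell* is a connected admissible set $U$, and its *size* is $|\partial U|$. It is *$\alpha$-good* if $\partial U$ is $\alpha$-linked in $G[U]$. A *network* is a family of disjoint cells, identified with the multigraph obtained by contracting them. Volumes in a network are degrees.

If the cells are $1/\Lambda$-good, any cut of $G$ can be rounded to a union of cells at a cost factor $O(\Lambda)$: move each cell to the side holding most of its boundary.

**Lemma 2.1.** *Let $\alpha\le1/100$. A network with cells of size at most $S$ has a coarsening with the same size bound, called* $(\alpha,S)$-tight, *such that:*

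1. *each new cell of size $d$ is $\Omega(\alpha/\log^2(4+d))$-good in the old network;*
2. *each admissible union $U$ of new cells with $|\partial U|\le S$ spans at most $\alpha\operatorname{vol}(U)/2$ edges, so that $\operatorname{vol}(U)\le2|\partial U|$;*
3. *two cells of sizes $d\le d'\le S/2$, with admissible union, share at most $\alpha d$ edges.*

**Lemma 2.2.** *If $T$ is $1/\Lambda$-linked in $G$, then $G$ has a* reduced *subgraph with the following properties. The set $T$ is still $1/\Lambda$-linked in it. Every $1/\Lambda$-linked set $Y$ in it satisfies $|Y|\le\Lambda^{O(1)}|T|$, and $T\cup Y$ is $\Lambda^{-O(1)}$-linked.*

**Lemma 2.3.** *Let a weighted graph have volume $N$ and vertex volumes at most $\sigma$. Suppose every cut with both sides of volume at least $N/4$ has weight at least $\psi N$. Then the graph is $\psi^2N/(C\sigma\log N)$-universal, with branch sets of $O(\psi^{-1}\log N)$ vertices.*

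**Blocks, hubs and switches.** A *block of size $q$* is a $q$-grid together with $q$ further disjoint connected subgraphs, its *ports*. The $i$-th port is adjacent to the $i$-th branch set of the top row. A block realizes any non-crossing matching of its ports. It also contains an $\Omega(q)$-grid whose four sides are wired to ports in cyclic order. Thus $n$ blocks of size $q$ whose ports can be joined in arbitrary pairs give a grid of area $\Omega(nq^2)$.

A *switch* is a family of disjoint connected subgraphs, again called ports, on which every subcubic graph can be realized by disjoint paths.

Let $X_n$ be an $n$-vertex graph of degree $r=\Lambda^{30}$ whose nontrivial eigenvalues are $O(\sqrt r)$. The *markers* of a model of $X_n$ are one vertex from each branch set. The markers of a grid are one vertex from each diagonal branch set. A model is *attached* to $T$ if its markers satisfy the conclusion of Lemma 2.2. Inside a cell, "reduced" and "attached" refer to the boundary of the cell.

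**Lemma 2.4.** *Let $w$ have total weight at most $n\sigma/\Lambda^C$. Suppose it can be sent to the $n$ markers of a model with vertex congestion at most $\sigma/\Lambda^C$.*

1. *If the model is a grid and the total weight is at least $2\sigma$, there is a block whose ports contain all but a $1/\Lambda$ fraction of $w$. Each port has weight between $\sigma$ and $3\sigma$.*
2. *If it is a model of $X_n$, there is a* core*: a model of an induced subgraph of $X_n$ of minimum degree at least $r/2$, whose branch sets cover $w$ and have weight at most $\sigma$ each.*
3. *In the latter case there is also a random switch whose ports have weight at most $\sigma\Lambda^{O(1)}$ and cover each weighted vertex with probability at least $1-1/\Lambda$. It has $n/\Lambda^{O(1)}$ additional, spare ports.*

By max-flow min-cut, the flow exists when the model is attached to $T$ and $w$ is supported on $T$ with values at most $\sigma/\Lambda^{O(1)}$. In particular, an attached $n$-grid and any $n$ terminals give a block of size $n/\Lambda^{O(1)}$ with one of these terminals in each port.

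A cell of size $d$ is a *$\sigma$-hub* if it has an attached model of $X_n$ with $n=\Lambda^Cd/\sigma$. The expander mixing lemma gives the following property of cores.

* **(F7)** Let $\kappa\ge\Lambda^{-6}$. Let $U$ be a set of $O(\kappa n)$ core vertices in which every core vertex has $\Theta(\kappa r)$ neighbors; a random set of density $\kappa$ qualifies with high probability. Then $U$ induces a graph of conductance $\Omega(1)$. After deleting $z$ vertices, one component of $U$ contains or is adjacent to all but $O(z)$ vertices of any given set of size $O(\kappa n)$.

**Corollary 2.5.** *Let $T$ be $1/\Lambda$-linked in $G'\subseteq G$, and let the reduced subgraph of $G'$ be $w\Lambda^C$-universal. Suppose disjoint blocks of size $q$ outside $G'$ have $w$ ports in total, each adjacent to its own terminal. Then $G$ has a grid of area $wq/\Lambda^{O(1)}$. This grid can be made a block whose ports use any $w$ prescribed further terminals.*

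## 3 Proof of Theorem 1.2

### 3.1 Excluding a small subcubic graph

**Theorem 3.1.** *There are constants $\delta>0$ and $K$ such that, if $G$ has treewidth $k$, is not $t$-universal, and has no $c$-grid, then $k\le(t^{1-\delta}c+t^K)\operatorname{polylog}k$.*

We use the structure theorem of Gorsky, Seweryn and Wiederrecht [GSW25, Theorem 1.1]. For non-planar $H$, every $H$-minor-free graph is a clique-sum of graphs nearly embedded in surfaces in which $H$ does not embed. The number of apices, and the number and width of the vortices, are $|V(H)|^{O(1)}$.

We also use a consequence of Euler's formula. A simple graph of Euler genus $t$ becomes 6-degenerate after deleting $O(t)$ vertices.

**Lemma 3.2.** *A graph of treewidth $k$ that is not $t$-universal has a minor of Euler genus $O(t)$ and treewidth at least $k/7-t^{O(1)}$.*

**Proof.** Add a disjoint $K_{3,3}$ to the excluded graph and apply the structure theorem. The surfaces have Euler genus $O(t)$. Let $a=t^{O(1)}$ be sufficiently large. A haven of order $k+1$ [ST93] points to one bag. Form a graph on this bag by making the neighborhood of each outside component a clique, and delete the apices. The result $G'$ is nearly embedded and inherits a haven $\beta$ of order $k-a$.

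Let $G_1$ be the part of $G'$ outside all vortices and their boundaries. Fix $Z\subseteq V(G_1)$ with $|Z|\le k-a^3$.

*Two components $A,B$ of $G_1-Z$ can be separated in $G'-Z$ by at most $a$ vertices.* Contract $A$, and each vortex disk, to a point. Keep one edge from $A$ to each of its neighbors on a vortex boundary. By Euler's formula, each face of this multigraph has $t^{O(1)}$ corners. The component $B$ lies in one face. Deleting the vortex bags at the ends of the corners of that face separates $B$ from $A$.

Call a component *large* if it meets $\beta(Z\cup Z')$ whenever $|Z'|\le a$. By the previous paragraph, at most one component is large.

Now contract all components. Each lies next to a vortex or is isolated. The resulting graph has treewidth less than $a$, by the genus–diameter bound [Epp00] followed by substituting the vortex bags. The sets $\beta(Z\cup Z')$ with $|Z'|\le a^2$ pairwise intersect, so one bag meets them all. That bag must contain a large component. The large components therefore form a haven, and $\operatorname{tw}(G_1)\ge k-a^3$.

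Delete $O(t)$ vertices of $G_1$, and order the rest so that each has at most six later neighbors. In $G$, contract each outside component into its earliest remaining neighbor. This gives a minor $G_2$ of $G$ that is a subgraph of $G_1$. In a tree decomposition of $G_2$, add to each bag the later $G_2$-neighbors of its vertices. This covers all remaining edges of $G_1$ and multiplies bag sizes by at most 7. ∎

**Proof of Theorem 3.1.** A non-spherical embedding of face-width at least $Cc$ has a $c$-grid [DFHT05]. Cutting along short non-contractible curves, and using the planar grid theorem [RST94], gives:

$$\text{if a graph of Euler genus } h \text{ has no } c\text{-grid, deleting } O(hc) \text{ vertices leaves treewidth } O(c).\tag{1}$$

Suppose the theorem fails, and put $\Lambda=t^\delta$. By Lemma 3.2 and (F1), we may assume that $G$ is subcubic, has Euler genus $O(t)$, and has a 1-linked set of $tc/\Lambda$ terminals. By (1) we may also assume $\Lambda\ge\log^Ck$ and $c\ge t$.

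*Step 1: ribbons.* By (1) and repeated balanced separation, $G$ has a network of volume $O(tc)$ with cells of size $S=O(c)$. Take a $(\Lambda^{-2},S)$-tight network of $G$. It minimizes the potential in the proof of Lemma 2.1, so its volume is also $O(tc)$.

Call a cell a *node* if its size exceeds $S/2$. Add $O(t)$ nodes so that the other cells induce a 6-degenerate simple graph. By Lemma 2.1(3), only $O(tc/\Lambda^2)$ edges join two non-nodes. Delete them. By Euler's formula, only $O(t)$ non-nodes now have three or more neighbors. Make them nodes too.

Assign each remaining cell to the neighbor with which it shares more edges. If it has two neighbors, and shares $x$ edges with the other one, replace it by at least $x/\Lambda^3$ disjoint paths between them. We obtain a multigraph $M$ on $O(t)$ nodes.

Discard nodes of size below $c/\Lambda^5$ or of Euler genus above $\Lambda^5$. By (1) and Lemmas 2.2 and 2.4, each other node contains a block whose ports have weight $\Lambda^{O(1)}$ and cover all but a $\Lambda^{-5}$ fraction of its edges. Discard the uncovered edges.

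Contract the ports and the top row of each block to a point. The edges of $M$ fall into $O(t)$ classes, in which consecutive edges bound two-sided faces. Discard classes smaller than $c/\Lambda^5$. In total we have discarded $O(tc/\Lambda^5)$ edges of $M$.

The remaining simple graph has treewidth at least $t/\Lambda^5$. Otherwise a balanced separator would partition $G$ into admissible sets by cutting $O(tc/\Lambda^2)$ edges, contrary to linkedness. As the graph has $O(t)$ vertices, it has a clique minor of order $t^{1/4}$ [AST90].

The rotation around a block runs up one side of its top row and down the other. So a constant fraction of each class is monotone, in the order of the ports, at both ends. Each class thus contains a *ribbon*: a monotone matching of $c/\Lambda^{O(1)}$ ports.

*Step 2: removing twists.* Call a ribbon *straight* if it reverses order and *twisted* otherwise. In a subcubic subgraph, we can shrink the ribbons by a constant factor so that those at each block occupy disjoint intervals. Ribbons can then be concatenated through blocks by nested arcs, and split at branch nodes. A concatenation is straight exactly when it uses an even number of twisted ribbons.

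Let $j=t^{\Omega(1)}$, with an exponent independent of $\delta$. Take $j^C$ *sites*, each a subcubic tree with seven leaves, and $M'=Cj^2$ *middle* vertices. Join every leaf to every middle vertex, and expand vertices into trees to make the graph subcubic. A subdivision of this graph occurs in $M$. The root block of each site has seven disjoint intervals that lead to its seven leaves.

For each site and middle vertex, four of the seven routes to the root of the middle tree have the same twist parity. So each site has four leaves and a parity that work for at least $M'/70$ middle vertices. Keep half the sites, all with the same parity. Among any 141 of their sets of middle vertices, two share $\Omega(M')$ elements. By Ramsey's theorem, there are $j^2$ sites of which every two share $\Omega(M')$.

Arrange these sites in a $j\times j$ array. Join neighbors through distinct shared middle vertices, using the four leaves in their cyclic order. All these ribbons are straight. The blocks therefore form a grid of side $jc/\Lambda^{O(1)}$, which exceeds $c$ for small $\delta$. ∎

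### 3.2 Thinning a network

For a partition and a set of vertices, the *home* of the set is the part holding the most of its volume. Its vertices in other parts are *misplaced*.

**Lemma 3.3.** *Let a weighted graph of volume $N$ become a $(1/10,V)$-expander after deleting volume $\beta N$. Consider disjoint groups of volume at most $s$, whose members have volume $\Theta(\sigma)$, where $V/\log V\ge Cs/\beta^4$. Independently give each group $g$ a random matching, with edges of weight $\sigma$, that contains each pair with probability $\Omega(1/|g|)$.*

*With probability at least $0.9$, every partition that cuts weight $z$ has misplaced volume $O(z\log V+\beta N)$, summed over the groups.*

**Proof.** Work in the expander and put $t=C\log V$, so that $p_t(u,v)\le2d(v)/V$ by (F5). For a set $A$, let $f(v)=p_t(v,A)$. Then $\sum_v d(v)|f(v)-1_A(v)|\le t|\partial A|$.

Draw $b=CN/(\beta^2V)$ vertices $u_i$ of $A$ proportionally to volume. The estimate
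$$\hat f(v)=\frac{\operatorname{vol}A}{b}\sum_i\frac{p_t(u_i,v)}{d(v)}$$
has mean $f(v)$ and variance at most $\beta^2$. For some draw, the set $\hat A=\{\hat f\ge1/2\}$ therefore differs from $A$ by volume $O(t|\partial A|+\beta N)$. Rounding $\operatorname{vol}A$ to an integer, there are only $V^{O(b)}$ possible sets $\hat A$.

For fixed $\hat A$, the expected matching weight that it cuts is at least a constant times its misplaced volume. By Hoeffding's inequality, a shortfall of $\beta N$ has probability $\exp(-\Omega(\beta^2N/s))$. A union bound proves the lemma for bipartitions.

For a general partition, two-color its parts at random. In expectation, at least a quarter of the misplaced volume stays misplaced. ∎

Our random matchings are *reflections* $i\mapsto a-i \pmod q$, with $a$ uniform, on the ports of a block. They are non-crossing.

The next lemma allows cells to carry *stubs*, which are extra weighted boundary edges. Stubs are used only in Section 4.4.

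**Lemma 3.4.** *Let $1/\alpha\le\Lambda\le D\le\sigma^{1/C}$. Let $\Gamma$ be an $(\alpha,\sigma D^CJ)$-sparse network of volume $N$ with $1/\Lambda$-good cells. Suppose each cell is small (size at most $2\sigma$), a $\sigma$-hub, or* plain *(size at most $\sigma D$). A cell of size $d$ may have stubs of total weight at most $\kappa d$, each of weight at most $\sigma/\Lambda^C$, where $\kappa\le1/C$. Let $P$ be the weight of all stubs. Then one of the following holds.*

* ***Thin outcome.*** *There is a weighted minor $H$ of $G$ whose vertices are pieces of cells, each of volume $O(\sigma)$. The pieces of a cell of size $d$ have total volume $\Theta(d)$, and $H$ retains all but weight $O(\alpha N)$ of the edges and stubs. Every partition of $H$ that cuts weight $z$ has misplaced volume, summed over cells, at most $\Lambda^{O(1)}z+O(\alpha N+\kappa P)$.*
* ***Thick outcome.*** *There is a graph $B$ on at least $N/(\sigma D^{O(1)})$ plain cells, of maximum degree $D^{O(1)}$, in which every set $A$ of at most $J$ vertices has $|\partial A|\ge|A|/D^{O(1)}$. Each edge has a* link*: $\sigma/D^{O(1)}$ edge-disjoint paths of $\Gamma$ through non-plain cells of total volume $\sigma D^{O(1)}$. Each link meets at most $D^{O(1)}$ others.*

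**Proof.** Apply Lemma 2.4 to the edges and stubs of each hub and each plain cell. Let $H_0$ arise from $\Gamma$ by replacing plain cells with their ports, omitting ports that have fewer than $\alpha\sigma$ edges of $\Gamma$. This loses $O(\alpha N)$ edges.

Put $V=\sigma D^7$. Repeatedly remove from $H_0$ a set of volume at most $V$ whose remaining boundary is less than a tenth of its volume.

*Case 1: the removed volume is at most $C\alpha N$.* Let $H$ consist of the small cells, the ports with a random reflection in each plain cell, and the cores. Give the edges of each core equal weights that sum to the size of its hub.

Consider a partition of $H$. Since cores expand, moving each core to its home moves volume $\Lambda^{O(1)}z$. Call a port *full* if it has at least $\sigma/2$ edges of $\Gamma$. Lemma 3.3, applied to $H_0$, bounds the misplaced volume of full ports.

The other ports have total volume $O(P)$ and form an $O(\kappa)$ fraction of each cell. With probability at least $1/2$, all but volume $O(\kappa P)$ of them are matched to full ports. Such a port is misplaced only if its partner is misplaced or their edge is cut. This gives the thin outcome.

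*Case 2: more volume is removed.* Then the removed sets span more than $3\alpha N$ edges. Put $\lambda=\sigma/D^{C}$. Join two plain cells if some removed set contains $\lambda$ edge-disjoint paths between their ports that avoid all other ports. Each removed set and each plain cell has $D^{O(1)}$ ports, which gives the bounds on degrees and links.

Suppose that deleting $N/(\sigma D^{C})$ edges broke this graph into components of at most $J$ vertices. Delete the plain cells at those edges. Inside each removed set, separate every two plain cells from different components by deleting fewer than $\lambda$ edges. In all, fewer than $\alpha N$ edges of $\Gamma$ are lost. The remaining edges of the removed sets, more than $2\alpha N$ of them, then lie in disjoint sets of volume at most $\sigma D^{O(1)}J$. This contradicts sparsity.

Hence repeatedly removing poorly expanding sets of at most $J$ vertices leaves the required graph $B$. ∎

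We use $B$ through the following observation.

* **(T)** Take a subdivision in $B$ of an $n$-vertex cubic expander, with boundedly many pendant paths per vertex. In the union of its cells and links, the end edges of the links at branch vertices and leaves are $D^{-O(1)}$-linked. There are at least $n\sigma/D^{O(1)}$ of them.

Indeed, since cells are good, every path of $B$ carries $\sigma/D^{O(1)}$ units of flow, with total congestion $D^{O(1)}$.

### 3.3 Collecting blocks

**Lemma 3.5.** *Let $T$ be $1/\Lambda$-linked, and let $d\Lambda^C\le k'\le|T|/\Lambda^C$. Consider disjoint cells of sizes in $[d,2d]$ such that:*

* *every admissible set containing one of them has boundary at least $d/\Lambda$;*
* *every admissible set containing all of them has boundary at least $k'$;*
* *in each cell, any $d/\Lambda^3$ boundary edges include one edge at each port of some block of size $q$.*

*For every $w\le k'q/(d\Lambda^C)$, either $G$ has a grid of area $wq/\Lambda^{O(1)}$, or some subgraph of treewidth $|T|/\Lambda^{O(1)}$ is not $w\Lambda^{O(1)}$-universal.*

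**Proof.** Contract the cells, and join each terminal to a sink with capacity $\Lambda^{-10}$. There is a flow of value $k'$ to the sink in which cell $i$ sends $\pi_i$, with polynomially many $\pi_i$ nonzero.

Put $Q=d/(C\Lambda^2)$. Keep cell $i$ with probability $\min\{1,\pi_i/Q\}$, and give it demand $\max\{\pi_i,Q\}/2$. By (F3) and Chernoff's bound, we can keep at most $2k'/Q$ cells whose demands are feasible and total at least $k'/4$. Restart each flow path at the last kept cell on it.

Delete the kept cells and prune $T$ by (F2). The pruned terminals absorb at most $k'/100$ flow. So $\Omega(k'/d)$ cells each send $\Omega(Q)$ flow to surviving terminals. By integrality, each has $\Omega(Q)$ boundary edges that are joined to distinct surviving terminals by edge-disjoint paths. Build a block on these edges in each cell, and apply Corollary 2.5. If $w<q$, one block suffices. ∎

### 3.4 From hubs to the whole graph

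**Proposition 3.6.** *There is a constant $K'$ such that, for every sufficiently small $\gamma>0$, the following holds. Let $G$ have treewidth at least $k\ge c^{1+K'\gamma}$, where $c\ge\log^{C(\gamma)}k$. If $G$ is not $(k/c^{1-\gamma})$-universal, then it has a $c$-grid.*

*If moreover $k\ge c^{3/2}$, then $G$ has a grid of area $kc^{\gamma/3}$, or a subgraph of treewidth at least $kc^{-\gamma^2/100}$ that is not $(k/c^{1-\gamma/2})$-universal.*

**Proof.** Let $\xi=1/(10K)$. For $k\le c^{1+2\xi}$, use Theorem 3.1. Otherwise, at a polylogarithmic loss, assume that $G$ is subcubic with $k^{O(1)}$ vertices and a 1-linked set $T$ of size $k$. Set
$$\alpha=c^{-\gamma^3},\quad\Lambda=\alpha^{-2},\quad\theta=\alpha^{1/4},\quad\sigma=c^{1-2\gamma},\quad s=c^{1+K'\gamma},\quad\lambda=sc^\gamma,\quad S=c^{1+\xi}.$$

Consider a $1/\Lambda'$-good cell of size $d\in[s,S]$, where $\Lambda\le\Lambda'\le(d/c)^{1/C}$. By Theorem 3.1, applied to its reduced subgraph, it is either a $\sigma$-hub or *flat*. Here flat means that it has an attached grid of side $c\Lambda'^{O(1)}$, large enough to give the third condition of Lemma 3.5 with $q=c$.

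*Step 1: anchors.* Take an $(\alpha,S)$-tight network, and call cells of size at least $\lambda$ *anchors*. Suppose some set of non-anchors spans at least $\theta$ times its volume. By (F2), it has a subset $U$ of several cells in which the volumes are $\theta/\operatorname{polylog}k$-linked. Apply Lemma 3.4 to $U$, with $\sigma/\Lambda^C$ in place of $\sigma$, sparsity $\alpha^{2/3}$, $D=c^{O(\gamma)}$ and $J=c^{\xi/2}$.

In the thin outcome, the error term is much smaller than any balanced cut of $U$. Lemma 2.3 applied to $H$ then shows that $U$ is $\Lambda^C\operatorname{vol}(U)/\sigma$-universal, with markers at network edges. If $U$ is not admissible, $G$ has the required universality. Otherwise $U$ is a $\sigma$-hub, and tightness gives $|\partial U|>S$. Make it an anchor.

In the thick outcome, (F2) and Lemma 2.3 give a subdivided expander in $B$ with $n=c^{\xi/4}$ branch vertices, whose cells and links have volume $n\sigma D^{O(1)}\le S$. Take a tight coarsening of this set with parameter $D^{-C}$. By (T), one new cell has size at least $n\sigma/D^{O(1)}$. It is $D^{-O(1)}$-good, so it is a hub or flat. Make it an anchor.

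Repeat until every set of non-anchors spans less than $\theta$ times its volume.

*Step 2: flat cells.* Apply Lemma 3.5 to each dyadic size class of flat cells, with $q=c$, $k'=k/D^C$ and $w=k/(c^{1-\gamma/2}\Lambda^C)$. Its first condition follows from tightness. If its second condition holds for some class, we are done.

Otherwise an admissible union $F$ of cells contains all flat cells and has $|\partial F|\le k/100$. Choose $F$ with minimum boundary and delete it. By minimality, each remaining cell keeps half its edges, the remaining terminals are $\Omega(1)$-linked, and the anchors are pairwise $\Omega(\lambda)$-connected. Every remaining cell of size at least $s$ is a hub. We show that $G$ is now universal.

*Step 3: routes.* Order the non-anchors so that each has at most a $2\theta$ fraction of its original edges going to later non-anchors. A *descent* repeatedly follows a uniformly random one of the other edges, until it reaches an anchor. For each network edge, form a *route* from that edge and independent descents from its two ends. The expected number of descents using a given edge at step $i$ is at most $3(6\theta)^{i-1}$.

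For a set $A$ of anchors, let $W(A)$ be the expected number of routes with exactly one end in $A$. Let $\pi(A)$ be the expected number of terminals whose descent ends in $A$. Let $f(v)$ be the probability that a descent from $v$ ends in $A$. Rounding $f$ at $1/2$ gives a cut of $O(W(A))$ edges, and changes the terminal weight of its side by $O(W(A))$. Hence, for nontrivial $A$,
$$W(A)=\Omega(\lambda),\qquad W(A)=\Omega(\min\{\pi(A),\pi(\bar A)\}).\tag{2}$$

Sample routes by a Poisson process of intensity $1/\sigma$. The *objects* are the non-hub cells and the branch sets of the cores. With high probability, routes have length $O(\log k)$, each object is used by at most $b=O(s/\sigma)$ routes, and each edge or branch set is used by $O(\log k)$.

The *tail* of a route consists of the objects it uses after step $j$. Choose the constant $j=j(\gamma)$ so that the routes whose tails meet any given route have intensity at most $b^{-2}$. Discard every route that meets the tail of another.

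Put $\mu=W(A)/\sigma$. If $\mu/4$ routes crossing $A$ are discarded, there are $y=\mu/(Cb\log k)$ disjoint pairs of routes that witness this. That has probability at most $(e\mu b^{-2}/y)^y\le2^{-y}$. By (2) and (F3), every $A$ is crossed by $\Omega(W(A)/\sigma)$ remaining routes.

*Step 4: colors.* Color routes and objects independently with $0,1,\dots,h$, where $h=C\log^3k$. Then give the objects in each remaining tail the color of their route; these objects are private to it. A route is monochromatic with probability $h^{-O(j)}$. By (F3) and (F4), every $A$ is crossed by at least $W(A)/(\sigma\Lambda)$ monochromatic routes of each color. Each core vertex has only $O(\log k)$ recolored neighbors, so (F7) applies to every color class.

Choose a set $Y$ of branch sets of color 0, taking $\pi(a)/(\sigma\Lambda^4)$ from anchor $a$, rounded at random. Then $|Y|=\Omega(k/\sigma\Lambda^4)$. By (2) and (F3), $W(A)=\Omega(y\sigma\Lambda^4)$ whenever both sides of $A$ contain $y$ members of $Y$.

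We claim that any two disjoint $y$-subsets of $Y$ are joined by $\Omega(y)$ disjoint paths of any given color $i\ge1$. Suppose a separator $Z$ has $|Z|\le y/C$. By (F7), all but $O(|Z|)$ of the relevant branch sets lie on the majority side of their hub. By goodness, all but $O(\Lambda|Z|)$ boundary edges of non-hub cells of color $i$ lie on the majority side of their cell.

The resulting cut of the anchors has $y/2$ members of $Y$ on each side, and is crossed by at most $\Lambda^2|Z|$ routes of color $i$. But it is crossed by $\Omega(y\Lambda^3)$ of them, a contradiction.

Thus $O(\log k)$ colors realize a perfect matching across any bisection of $Y$. By (F6), $G$ has an expander minor on $Y$ of polylogarithmic degree. Lemma 2.3 shows that $G$ is $(k/c^{1-\gamma})$-universal. ∎

**Proof of Theorem 1.2.** Fix a small $\gamma$. We claim that for $\log^Ck\le c\le k^{2/3}$, treewidth $k$ forces $(k/c^{1-\gamma})$-universality or a grid of area $kc^{\gamma/3}$.

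If $c\ge k^{0.6}$, the $c$-grid from Proposition 3.6 suffices. Otherwise use induction on $k$, applying the claim with $c^{1+\gamma/4}$ to the subgraph in Proposition 3.6. That subgraph is not universal enough, so it has a grid of area at least $kc^{-\gamma^2/100+\gamma/3+\gamma^2/12}$. This proves the claim.

Now take $c=\min\{\sigma,k^{2/3}\}$ and $\gamma_0=\gamma/5$. ∎

Walls are subcubic, so Theorem 1.2 and Lemma 2.2 give:

$$\text{a } 1/\Lambda\text{-linked set of size } d \text{ has an attached grid of side } \sqrt d/\Lambda^{O(1)}.\tag{3}$$

## 4 Proof of Theorem 1.1

Let $G$ have large treewidth $k$, and put $L=\log k$. We find a grid of area $\Omega(k/L)$. We may assume that there is no grid of area $k$. By Theorem 1.2, for $\Lambda\ge L$,

$$\text{every subgraph of treewidth at least } k/\Lambda \text{ is } k/\Lambda^{O(1)}\text{-universal.}\tag{4}$$

Below, $\Lambda_0,c_{\max},z_0,z_1,S_1,S$ are fixed powers of $L$, each sufficiently large in terms of the earlier ones. After them we choose constants
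$$\gamma_0\gg\gamma\gg\gamma'\gg\varepsilon_1\gg\varepsilon_2\gg\varepsilon_3\gg\varepsilon_4\gg\varepsilon_5\gg1/m_0.$$

### 4.1 Reducing the degree

We allow degree reduction to lose a non-constant factor only when it also produces subgraphs of large treewidth.

**Lemma 4.1.** *For some $m\in[m_0,S^2]$, there is a subgraph of maximum degree at most $\Delta=C\log^2m$ with a set $T$ of at least $km^{-2\varepsilon_5}$ terminals such that:*

1. *$T$ is $L^{-O(1)}$-linked;*
2. *every partition with at most $S^2$ terminals per part cuts at least $|T|/\Delta^{O(1)}$ edges;*
3. *if $m>m_0$, then $T$ splits into sets of sizes in $[m,2m]$ that are $\log^{-4}m$-linked in disjoint subgraphs.*

**Proof.** Start with a node-well-linked set $T_0$ of size $\Omega(k)$. Choose the largest $m\le S^2$ for which some $T'\subseteq T_0$, of size $n\ge km^{-\varepsilon_5}$, satisfies (3) of this lemma using subgraphs of degree at most $\log^2m$. If there is no such $m>m_0$, take $m=m_0$ and $T'=T_0$.

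Put $Q=m^{10}$. We add matchings on $T'$ in rounds, following the entropy argument of [KKOV07]. Suppose a partition with parts of size at most $Q$ cuts at most $n/C$ of the matching edges chosen so far. Split its parts into two balanced sides, and match $n/3$ terminals across by disjoint paths.

Give each terminal a distribution, initially concentrated on itself, and average along each matching. At most $n/C$ total mass has left its own part. So each round adds $\Omega(n)$ to the total entropy. After $i$ rounds the entropy is at most $n(1+\log Q)+in/C$. The process therefore stops after $O(\log Q)$ rounds. In the union $G_1$ of the paths, every partition with at most $Q$ terminals per part cuts $\Omega(n/\log Q)$ edges.

The same holds, with a smaller constant, for parts with at most $S^2$ terminals. Otherwise refine such a partition by (F2). Pieces with more than $Q$ terminals would then cover $\Omega(n/\log^2Q)$ terminals. Some dyadic class of size $m'>Q$ would cover $n/\operatorname{polylog}m'$, contradicting the choice of $m$.

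Add the subgraphs witnessing the choice of $m$ to $G_1$. Discard components with fewer than $L^C$ terminals, and let $T$ be the remaining terminals. Group $T$ along edge-disjoint trees, with between $L^C$ and $O(\Delta L^C)$ terminals each, and choose one representative per group.

It remains to link the representatives while adding only $O(1)$ to the degree. By (F6), $T_0$ is $L^{-O(1)}$-linked in a subgraph of degree $L^{O(1)}$. By (F1) and Lemma 2.2, its reduced subgraph contains a subcubic graph with a 1-linked set that is joined to $T_0$ by $k/L^{O(1)}$ disjoint paths. Add this graph, these paths, and a linkage from the representatives to their ends. ∎

From now on $G$ is this subgraph.

### 4.2 Bounding the volume

**Lemma 4.2.** *Let $\Lambda$ be a fixed power of $L$ for which $T$ is $1/\Lambda$-linked. Let $\Gamma$ be a $(1/100,S')$-tight network of $G$, where $\Lambda^C\le S'\le\operatorname{polylog}k$. There is an admissible union $F$ with $|\partial F|\le k/\Lambda^5$ such that $\Gamma-F$ has volume at most $k\Lambda^{O(1)}$ and conductance $\Lambda^{-O(1)}$. Every admissible union with boundary at most $S'$ in $\Gamma-F$ keeps at least half of its original boundary.*

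**Proof.** Let $\sigma_1=\Lambda^C$, $R=\sigma_1^C$ and $M=R^3$, where $S'\ge R^C$. Choose an admissible union $F$ minimizing $M|\partial F|$ plus the volume outside $F$. If the minimum is at most $Mk/\Lambda^5$, the conclusions follow by comparing $F$ with $F\cup A$. We show that it is.

Among cells of size below $R$, repeatedly find a set spanning a quarter of its volume, and use (F2) to extract an expander spanning an eighth of its own volume. By tightness it has volume at least $S'$. Its volume is $k^{O(1)}$, since $G$ has treewidth at most $k$. By Lemma 2.3 it is an $R\Lambda^C$-hub, with respect to all its network edges. These expanders form one class.

Divide the cells of size at least $R$ into dyadic size classes, and each class into $\sigma_1$-hubs and non-hubs. Put $k'=k/\Lambda^{O(1)}$, with an exponent much smaller than that of $\sigma_1$. It suffices to find, for each class, an admissible set of boundary at most $k'$ outside which the class has volume at most $Mk'$. Indeed, the union of these sets can be rounded to cells, and at least half the volume of any set of leftover cells is boundary.

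*Non-hubs.* By Theorem 1.2, a non-hub of size $d$ has an attached grid of area $d\sigma_1^{\gamma_0}/\Lambda^{O(1)}$. If no such admissible set exists, Lemma 3.5 and (4) give a grid of area $k'\sigma_1^{\gamma_0}/\Lambda^{O(1)}>k$.

*Hubs.* Consider a class of $\sigma$-hubs for which no such set exists. By max-flow min-cut, there are weights $\pi_U\le\operatorname{vol}(U)/M$, of total $k'$, that can be sent to $T$ with at most $1/\Lambda$ per terminal. They are $\Omega(1)$-linked once the hubs are contracted.

Put $Q=\sigma^C$. By tightness and the choice of $R$ and $S'$, the hubs are pairwise $Q\sigma^2$-connected. By (F3), we can therefore round at random so that every nonzero weight is at least $Q$, the weights remain $\Omega(1)$-linked, and $\pi_U\le\operatorname{vol}(U)/\sigma^2$.

Split each weighted hub's core into two random halves, and let $G'$ be $G$ minus the second halves. For each bipartition of these hubs, fix a maximum family of edge-disjoint paths across it that are internally disjoint from the hubs. By (F3) and (F4), a constant fraction of each family survives in $G'$. By (F7), any choice of $\pi_U/\sigma$ branch sets from each first half then gives a $\Lambda^{-O(1)}$-linked set in $G'$.

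The second half of $U$ is an expander on $\Omega(\sigma\pi_U)$ vertices. It contains $\Omega(\pi_U/Q)$ blocks of size $q=\sqrt{Q\sigma}/\Lambda^{O(1)}$, whose ports are adjacent to the first half. There are $\Theta(k'q/Q)$ ports in all. By (4), $G'$ is universal enough for Corollary 2.5. We obtain a grid of area $k'\sigma/\Lambda^{O(1)}>k$, a contradiction. ∎

Apply Lemma 4.2 with $S'=2S$. Let $\Gamma_0=\Gamma-F$, and let $N$ be its volume. For a power $\Lambda_0$ of $L$ that does not depend on $S$, the edges of $\Gamma_0$ together with $T$ are $1/\Lambda_0$-linked. Lemma 4.1(2) gives
$$km^{-3\varepsilon_5}\le N\le k\Lambda_0 .$$

**Lemma 4.3.** *There is an absolute $\varepsilon>0$ with the following property. Suppose disjoint subgraphs $G_i$ contain $L^{-\varepsilon}$-linked sets $T_i$, of sizes between $c_{\max}^{1/4}$ and $2S^2$ and of total size at least $kL^{-\varepsilon}$. If $T\cup\bigcup_i T_i$ is $1/\Lambda_0$-linked, then $G$ has a grid of area $k/\sqrt L$.*

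**Proof.** Keep one dyadic class, with $n$ sets of size about $d$. Apply Lemma 4.2 with $\Lambda=\Lambda_0^C$ and $S'=\Lambda^C$. We may assume $d\ge\Lambda^C$. Almost all of $\bigcup T_i$ lies outside the new set $F$.

Pick $d^{2/3}$ such points from most of the $T_i$. Join the cells containing them along the edges of an expander, by network paths of length and congestion $\Lambda^{O(1)}$. Let $Z$ be the union of the cells used. Then $|\partial Z|\le nd^{2/3}\Lambda^{O(1)}$, and $\partial Z$ is $\Lambda^{-O(1)}$-linked in $G[Z]$. By Lemmas 2.3 and 2.4, $G[Z]$ has a random switch covering almost all of $\partial Z$, with $\Lambda^{O(1)}$ edges per port.

For most $i$, deleting $Z$ removes at most $d^{0.7}$ points of $T_i$ and cuts at most $d^{0.7}$ edges of $G_i$. Prune $T_i$ by (F2). Take $\Omega(d^{2/3}L^{-\varepsilon})$ edge-disjoint paths in $G_i$ from surviving points to picked points, and stop them at $\partial Z$. By Hall's theorem, most $i$ can keep $d^{0.6}$ paths, with all kept paths ending at distinct ports.

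By (3) and Lemma 2.4, $G_i-Z$ has a block of size $\sqrt d\,L^{-O(\varepsilon)}$ on the last edges of these paths. The switch joins the blocks into a grid of area $kL^{-O(\varepsilon)}$. ∎

In particular we may assume $m\le c_{\max}$.

### 4.3 Packing small patterns

In this subsection $\Lambda$ may be a constant. A *host* with parameters $\sigma,\Lambda\le z_0$ is a weighted graph $H$ of volume $N_H\in[k/z_0,kz_0]$, with vertex volumes at most $\sigma$ and at most $z_0$ neighbors per vertex. It is drawn in $G$ as follows.

- Vertices are disjoint connected subgraphs.
- Each edge has a *link* that joins its ends and avoids the other vertices.
- Two vertices *conflict* if they are equal, or if links of distinct edges at them meet. Each vertex conflicts with at most $\Lambda$ vertices.

A host also has disjoint vertex sets, called *batteries*, of total volume at least $N_H/\Lambda$. Either these are all the singletons, or there is $p$ with $\log(p\sigma)\le\Lambda$ and $p\sigma L\le z_0$ such that:

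- links are disjoint, and members of batteries have volume at least $\sigma/\Lambda$;
- each battery has volume between $p\sigma/\Lambda$ and $p\sigma L$;
- each battery has a private subgraph in which any $p$ or fewer members can be made the ports of a block.

Each cell of $\Gamma_0$ may meet the subgraphs belonging to at most $z_0$ vertices. Finally, we require:

$(*)$ *In every partition that cuts weight at most $N_H/\Lambda$, at least 99% of the battery members, by volume, lie in a part that has volume above $S_1$ and contains 99% of their battery.*

For singletons, $(*)$ holds whenever $H$ is a $(C/\Lambda,S_1)$-expander.

A *pattern* is a subcubic graph $\Pi$ with at most $z_1^3$ vertices. At most $|\Pi|/z_1$ of its leaves are *exits*. If the batteries are not singletons, other leaves may be grouped into *plugs* of $p/\Lambda^C$ leaves. Each plug leaf has its own non-leaf neighbor.

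**Lemma 4.4.** *There are a switch and, disjoint from it and from each other, $N_H/(\sigma\Lambda^{O(1)}L|\Pi|)$ models of $\Pi$ in $H$ with the following properties. Exits reach distinct ports of the switch. Each plug uses members of its own battery, assigned to its leaves in any way we like. Within a model, different vertices and edges conflict only when they are incident.*

**Proof.** Let $\eta=1/(C\Lambda)$. To *trim* a graph means to remove sets of volume at most $S_1$ with remaining boundary below $\eta$ times their volume, until an $(\eta,S_1)$-expander remains. Let $H_0$ be the trimmed $H$.

*Step 1: the switch.* Put $b=z_0^C$ and $\rho=\eta/(C\Lambda)$. Partition $H_0$ into connected groups of volume between $b$ and $b^2$, and select each group with probability $\rho$. By (F5), a stationary walk is in distinct groups at suitably spaced times, except with small probability. So we can fix a selection for which a stationary walk of length $t_0=\Lambda^{O(1)}$ hits a selected group with probability $1-O(\rho)$, and the vertices conflicting with selected groups have volume $O(\Lambda\rho N_H)$.

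Join the selected groups along the edges of an expander, by paths in $\Gamma_0$ of length and congestion $z_0^{O(1)}$. Reserve the groups and all cells on these paths. Vertices whose subgraphs meet these cells are *spent*. Their volume is at most $N_Hz_0^{O(1)}/b$.

An *exit walk* stops at the first vertex that conflicts with a selected group. For each possible last edge, fix a continuation in $G$ to the first reserved vertex. The endpoints are $b^{-O(1)}$-linked in the reserved graph. By (4) and Lemma 2.4, it has a switch with $b^{O(1)}$ endpoints per port that covers all but a $b^{-C}$ fraction of them. Last vertices with uncovered endpoints are also spent.

We find the models one at a time. After each, we spend the vertices conflicting with it, its batteries, and the last vertices leading to its switch ports. A model will have $|\Pi|L\Lambda^{O(1)}$ vertices, so it spends volume $|\Pi|\sigma L\Lambda^{O(1)}$. It suffices to find one more model while the spent volume is at most $\rho N_H/t_0$.

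Delete from $H_0$ the spent vertices and those conflicting with selected groups. Also delete each vertex whose exit walk, with probability above $1/2$, meets a spent vertex or lasts more than $t_0$ steps. This deletes volume $O(\Lambda\rho N_H)$. Trim again, and call the result $H_1$.

*Step 2: making distances robust.* Put $z=z_1^4$. Choose $t=O(\eta^{-2}\log z)$ so that $p_t(u,v)\le d(v)z^{-100}$ in $H_1$. Choose $\epsilon=\eta^2/C$ so that $e^{100\epsilon t}\le z$. For a vertex set $X$, define
$$W_v=\sum_ue^{-\epsilon\operatorname{dist}_{H_1-X}(v,u)},\qquad \nu_v(u)=e^{-\epsilon\operatorname{dist}_{H_1-X}(v,u)}/W_v,$$
with $W_v=1$ for $v\in X$. Choose $X$ to minimize $\sum_vd(v)\ln W_v+z^{30}|X|$. Then $\operatorname{vol}X\le N_Hz^{-28}$.

For vertices $v,v'$ at distance $i$ we have $\nu_{v'}\ge e^{-2\epsilon i}\nu_v$. The *overlap* of $v$ and $v'$ is $\sum_u\min\{\nu_v(u),\nu_{v'}(u)\}$.

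**Claim.** *Let $a,a'$ have overlap at least $1/z$, and let $|Z|\le z^{20}$. Suppose a $t$-step walk from either vertex avoids $Z\cup X$ with probability at least $1/2$. Then $H_1-Z$ has an $a$–$a'$ path of length $O(L/\epsilon)$.*

Suppose not, and let $v,v'$ be the ends of two such walks. Their overlap is at least $z^{-2}$. After deleting $Z$, every vertex is at distance at least $CL/\epsilon$ from one of them. So $\ln W_v+\ln W_{v'}$ drops by at least $z^{-2}/3$. The conditioned ends have probabilities at most $2d(\cdot)z^{-100}$. Hence $\sum d(v)\ln W_v$ drops by $\Omega(z^{98})>z^{30}|Z|$. This contradicts the choice of $X$ and proves the claim.

Correlated sampling [KT02] gives each $v$ a label with law $\nu_v$, such that adjacent vertices disagree with probability $O(\epsilon)$. Apply $(*)$ to the partition by labels, with the trimmed sets and deleted vertices as further parts. Two labels agree with probability at most the overlap. So there is a set $O$ of battery members, of volume at least $N_H/2\Lambda$, each having overlap at least $1/2$ with half of its battery.

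*Step 3: placing the vertices.* Choose $x_0\in O$ proportionally to volume, and walk $t$ steps to $v_0$. For each plug $i$, independently draw $x_i$ from the conditional law of $x_0$ given $v_0$. With high probability this law is at most $z^{-90}$ everywhere.

For each vertex of $\Pi$ outside the plugs, choose a *center* by a $t$-step walk. Start at $x_i$ if the vertex is adjacent to plug $i$, and at $x_0$ otherwise. From the center take one $t$-step walk, called a *ray*, for each incident edge. For an exit, also take an exit walk conditioned to succeed.

For plug $i$, fix a set $A$ of $p/(2\Lambda)$ battery members that have overlap at least $1/2$ with $x_i$. Start a ray from each with probability $\kappa$. By reversibility, the ray from $a$ meets another of these rays with probability at most
$$\kappa\Lambda\sum_{j,j'\le t}p_{j+j'}(a,A)\le\kappa\Lambda^{O(1)},$$
using (F5). For suitable $\kappa=\Lambda^{-O(1)}$, we get enough disjoint rays for the plug with constant probability. Condition on this, independently for each plug.

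For each ray end $a$, let $Z_a$ be the set of vertices with which a further $t$-step walk from $a$ conflicts with probability at least $z^{-6}$. Then $|Z_a|\le z^9$. With high probability:

- all walks in $H_1$ avoid $X$, and different plugs use different batteries;
- rays and exit walks of different pattern vertices do not conflict, and exits reach different ports;
- with probability at least $0.9$, the further walk from any end avoids $X$, and has no conflict with the rays or exit walks of other pattern vertices, or with any other set $Z_a$.

To see this, note that every position has marginal probability at most $z^5d(\cdot)/N_H$, so $X$ is avoided. Each other bad event compares at most $z^{15}$ vertices with a walk whose start has conditional probability at most $z^{-85}d(\cdot)$. Walks preserve these bounds, and the conditionings cost constant factors. A union bound applies.

*Step 4: placing the edges.* The two ray ends belonging to an edge of $\Pi$ have overlap at least $1/z$. Either they are within distance $6t$, or they are within $t$ and $2t$ of two vertices of overlap $1/2$.

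Process the edges in turn. Let $Z$ contain all vertices that conflict with earlier paths, with rays and exit walks of non-incident pattern vertices, or with the sets $Z_a$ of the other ends. Earlier paths have at most $z^4$ vertices and avoid the sets $Z_a$ of the present two ends. So the Claim applies and supplies the next path. ∎

We use $z_1\times z_1$ arrays of units as patterns, with exits along the boundary. If each unit yields a grid, then so does each model. The switch joins these grids, losing only a constant factor of their total area.

### 4.4 Completing the proof

A *$c$-family* is a family of disjoint cells of size at most $2S$, each a union of cells of $\Gamma_0$, with total size at least $Nc^{-\varepsilon_3}$. With $\Lambda=c^{\varepsilon_1}$, each member must be $1/\Lambda$-good and have a $c$-grid attached as in Lemma 2.2.

Let $c_0$ be a large power of $\Delta$, with exponent depending on $\varepsilon_3$. Let $c$ be the largest power of two in $[c_0,c_{\max}]$ for which a $c$-family exists. Put $c=1$ if there is none. If $c\ge\sqrt{c_{\max}}$, Lemma 4.3 finishes the proof, so assume otherwise.

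By (3), and by summing over dyadic sizes, we have for $\max\{c,c_0\}<c'\le c_{\max}$:
$$\text{the cells of }\Gamma_0\text{ of size at least } c'^3 \text{ have volume } O(Nc'^{-\varepsilon_3}).\tag{5}$$

**Claim 4.5.** *If $m>m_0$, then $N\ge km^{\varepsilon_5}$ or $c\ge m^{\varepsilon_4/3}$.*

**Proof.** Suppose not. Call a terminal *exposed* if its cell has at most $\Delta^C$ terminals per boundary edge. By Lemma 4.1(2), a $\Delta^{-O(1)}$ fraction of the terminals is exposed. Mark the cells of size at least $m^{\varepsilon_4}$. By (5), their volume is much smaller than $km^{-4\varepsilon_5}$.

While the marked volume is at most $km^{-4\varepsilon_5}$, averaging gives a subgraph from Lemma 4.1(3) with:

- at least $m/\Delta^{O(1)}$ exposed terminals in unmarked cells;
- at most $m^{1+4\varepsilon_5}$ network edges;
- at most $m^{1-\varepsilon_5}$ edges leaving marked cells or $F$.

The unmarked cells it meets have volume at most $m^{1+2\varepsilon_4}$. Take a tight coarsening of them with parameter $m^{-3\varepsilon_4}$. This cuts so few edges that almost all terminals of the subgraph lie in one new cell. That cell is $m^{-O(\varepsilon_4)}$-good and has size $m/\Delta^{O(1)}$. Mark it and repeat.

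By (3), the new cells form a $\Theta(m^{1/3})$-family, a contradiction. ∎

**Claim 4.6.** *$G$ has a grid of area $Nc^{\gamma'/3}/(c_0^{O(1)}L)$.*

These two claims prove Theorem 1.1. If $m=m_0$, then $c_0$ is constant and $N=\Omega(k)$. Otherwise Claim 4.5 and $N\ge km^{-3\varepsilon_5}$ give area at least $k/L$, since $c_0=\operatorname{polylog}m$.

**Proof of Claim 4.6.** Suppose first that $c=1$. By (5), we can delete the cells larger than $8c_0^3$ and trim to a $(1/10,S_1)$-expander of volume $\Omega(N)$. It is a host with $\sigma=8c_0^3$ and $\Lambda=O(1)$. Apply Lemma 4.4 to a wall with exits on its boundary.

Now let $c\ge c_0$. Put $\Lambda=c^{O(\varepsilon_1)}$ and $\alpha=c^{-\varepsilon_2}$. Contract the members of the $c$-family, and take an $(\alpha,S)$-tight coarsening, leaving any larger cell unchanged. By the tightness of $\Gamma_0$, merging loses only a constant factor of volume, and each member has a flow of value proportional to its size to the boundary of its new cell. So the cells with an attached $c$-grid, which we call *patches*, have volume $\Omega(Nc^{-\varepsilon_3})$.

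Delete every cell whose reduced subgraph has a $c^{1+\gamma'}$-grid. By the maximality of $c$, arguing as for (5), these cells have volume $O(Nc^{-\varepsilon_3(1+\gamma')})$. Then repeatedly delete cells that retain less than a $\sqrt\alpha$ fraction of their edges. This loses at most $\sqrt\alpha N$ further edges.

The resulting network $\Gamma_1$ is $(\sqrt\alpha,\alpha S)$-sparse, and its patches still have volume $\Omega(Nc^{-\varepsilon_3})$. By (3), its cells have size at most $c^{2+3\gamma'}$. By Proposition 3.6, all cells of size above $c^{1+O(\gamma)}$ are $c^{1-\gamma}$-hubs.

**Case 1: half the patch volume is in cells of size at least $c^{2-\gamma'}$.** Put $\sigma=c^{1-\gamma}$. By Theorem 1.2, such a patch of size $d$ is $d/c^{O(\gamma')}$-universal. Take a switch in it, by Lemma 2.4(3), and realize the following in the switch:

- connected pieces, each covering $\Theta(\sigma)$ boundary edges, joined by an expander;
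- a block of size $p=c^{1-O(\gamma')}$;
- a Beneš network from the pieces to the block.

The pieces form a battery, and they serve as the core of this hub. Apply Lemma 3.4 with $D=c^{O(\gamma)}$ and $J=S_1$, without stubs. In the thin outcome, $(*)$ follows from the bound on misplaced volume and the sparsity of $\Gamma_1$.

**Case 2: half the patch volume is in smaller cells.** Put $\sigma=c^{1-\gamma'/2}$, $p=c/\Lambda^C$, $\kappa=\alpha^{1/20}$ and $t=C\log c$. A patch now has too few neighbors to serve directly as a battery, so we first spread its ports.

From each such patch $U$, send $p$ units of flow along the $t$-step walk in $\Gamma_1$. Let $\ell_U(v)$ be the total load at $v$. Each edge carries at most $\Lambda^{-C}$. The *zone* of $U$ consists of the cells with $\ell_U(v)\ge\kappa d(v)/\sigma$. It contains $U$ and has volume $O(tp\sigma/\kappa)$. By (F5), almost all the flow leaves the zone. Stop the flow when it first does so.

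Select $U$ with probability $\kappa d(U)/(Ct^2p\sigma)$. A cell $v$ is *crowded* for $U$ if the other selected patches load it by at least $\kappa d(v)/\sigma$. By stationarity and Markov's inequality, this has probability at most $1/(Ct)$.

Discard flow that visits a crowded cell. Also discard flow that stops at a cell with a quarter of its edges going to crowded cells, or a quarter going to its own zone. By sparsity, the last kind is an $O(t\sqrt\alpha)$ fraction. Keep the selected patches that retain half their flow.

The retained flows pass through disjoint cells and stop outside all selected zones. Give each last edge, as a stub, weight $\sigma$ times its flow. For some selection, the stubs have total weight
$$P\ge\kappa Nc^{-\varepsilon_3}/\operatorname{polylog}c,$$
and weight at most $2\kappa d(v)$ at each cell $v$.

Delete the selected zones. Then repeatedly delete cells that retain less than an $\alpha^{1/4}$ fraction of their edges. Call the resulting network $\Gamma_2$. All but weight $O(\alpha^{1/4}N)=o(P)$ of the stubs lie at cells that retain a quarter of their edges; drop the others.

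By Lemma 2.4(1), most kept patches now give a block with $\Theta(p)$ ports, each carrying stubs of weight $\Theta(\sigma)$. The network $\Gamma_2$ together with these ports is a $(1/10,CS_1)$-expander. For each block, toss a coin. On heads, add a random reflection of its ports. On tails, declare its ports a battery.

Apply Lemma 3.4 to $\Gamma_2$, with $D$ and $J$ as in Case 1. In the thin outcome, add the ports and reflections to $H$. We check $(*)$.

A partition that cuts weight $z$ sends each cell to its home. It thereby induces a partition of $\Gamma_2$ and the ports that cuts weight
$$z'\le\Lambda^{O(1)}z+O(\alpha^{1/4}N+\kappa P).$$
By Lemma 3.3 with $V=c^5$, the ports misplaced from their block have volume $O(z'\log c+\alpha^{1/4}N)$. By expansion, ports in parts of volume at most $S_1$ have volume $O(z')$. Both quantities are $o(P)$ when $z\le N/\Lambda^C$. This proves $(*)$.

**The thin outcome.** In either case we have a host with parameters $O(\sigma)$ and $\Lambda^{O(1)}$. Take an array of plugs, and join neighboring plugs by twice-subdivided edges, as required to join their blocks. Each pattern vertex accounts for area $p/\Lambda^{O(1)}$. Lemma 4.4 gives total area
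$$\frac{Np}{\sigma\Lambda^{O(1)}L}\ge\frac{Nc^{\gamma'/3}}{L}.$$

**The thick outcome.** Now $B$ is a host with singleton batteries and parameters $D^{O(1)}$. We treat a cell as plain only if it is not a $\sigma$-hub. By Theorem 1.2, each plain cell then has an attached grid of side $q=\sigma^{1/2+\gamma_0/3}$.

A unit consists of a cubic expander on $n=\sigma^3$ vertices, with two subdivided pendant paths near each vertex. One path ends at a leaf. The other ends at an input of a Beneš network. The outputs are joined to neighboring units.

Let $G'$ be the union of the cells and links used by the expander and the first pendant paths, without their leaf cells. By (T), the last edges of those paths form a $D^{-O(1)}$-linked set of size $n\sigma/D^{O(1)}$. This remains true after adding, for each of the other pendant paths, its last vertex in $G'$.

Apply Theorem 1.2, with parameter $\sigma^{1/4}$, to the reduced subgraph of $G'$. If it has a grid of area $n\sigma^{1+\gamma_0/4}/D^{O(1)}$, use Lemma 2.4. Otherwise it is $n\sigma^{3/4}/D^{O(1)}$-universal, and we apply Corollary 2.5 to blocks of size $q/D^{O(1)}$ in the $n$ leaf cells.

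Either way, we obtain a block of area $n\sigma^{1+\gamma_0/5}$ whose ports lie at inputs of the Beneš network. That network puts them in the required order. A unit has $O(n\log n)$ vertices, so Lemma 4.4 gives total area
$$\frac{N\sigma^{\gamma_0/5}}{D^{O(1)}L}\ge\frac{Nc^{\gamma'/3}}{L}.$$
This completes the proofs of Claim 4.6 and Theorem 1.1. ∎

## 5 Applications

Every planar graph on $n$ vertices is a minor of an $O(n)$-grid [RST94], and a grid splits into smaller grids. This gives the following.

**Corollary 5.1.** *Let $H$ be a planar graph on $n\ge2$ vertices. Every graph of treewidth at least $Chn^2\log(hn)$ contains $h$ disjoint models of $H$.*

Demaine and Hajiaghayi [DH07] proved the next statement assuming that $f(g)=O(g^2\log g)$; see also [CC13]. It now holds unconditionally, since it uses only the existence of the grid.

**Corollary 5.2.** *Let $P$ be a minor-closed parameter that is positive on the $g\times g$ grid and is at least the sum of its values on components. Suppose $P$ can be computed in time $h(w)n^{O(1)}$ from a tree decomposition of width $w$. Then $P(G)\le k$ can be decided in time $(2^{O(w)}+h(w))n^{O(1)}$, where $w=O(g^2k\log(gk))$.*

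## References

- [AST90] N. Alon, P. Seymour, R. Thomas. A separator theorem for nonplanar graphs. *J. AMS*, 1990.
- [B+26] É. Bonnet et al. An exponent 8 bound for the grid-minor theorem. Lax Archive, lax-17, 2026.
- [CC13] C. Chekuri, J. Chuzhoy. Large-treewidth graph decompositions and applications. *STOC*, 2013.
- [CC15] C. Chekuri, J. Chuzhoy. Degree-3 treewidth sparsifiers. *SODA*, 2015.
- [CC16] C. Chekuri, J. Chuzhoy. Polynomial bounds for the grid-minor theorem. *J. ACM*, 2016.
- [CHJR19] W. Cames van Batenburg, T. Huynh, G. Joret, J.-F. Raymond. A tight Erdős–Pósa function for planar minors. *Adv. Comb.*, 2019.
- [Chu16] J. Chuzhoy. Improved bounds for the excluded grid theorem. arXiv:1602.02629.
- [CKL+07] J. Chen, R. Kleinberg, L. Lovász, R. Rajaraman, R. Sundaram, A. Vetta. (Almost) tight bounds and existence theorems for single-commodity confluent flows. *J. ACM*, 2007.
- [CT21] J. Chuzhoy, Z. Tan. Towards tight(er) bounds for the excluded grid theorem. *JCTB*, 2021.
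- [DFHT05] E. Demaine, F. Fomin, M. Hajiaghayi, D. Thilikos. Subexponential parameterized algorithms on bounded-genus graphs and H-minor-free graphs. *J. ACM*, 2005.
- [DH07] E. Demaine, M. Hajiaghayi. Quickly deciding minor-closed parameters in general graphs. *Eur. J. Comb.*, 2007.
- [DH08] E. Demaine, M. Hajiaghayi. Linearity of grid minors in treewidth with applications through bidimensionality. *Combinatorica*, 2008.
- [Epp00] D. Eppstein. Diameter and treewidth in minor-closed graph families. *Algorithmica*, 2000.
- [FHHP11] W. Fung, R. Hariharan, N. Harvey, D. Panigrahi. A general framework for graph sparsification. *STOC*, 2011.
- [GLSS15] D. Gavinsky, S. Lovett, M. Saks, S. Srinivasan. A tail bound for read-k families of functions. *RSA*, 2015.
- [GSTW25] M. Gorsky, G. Stamoulis, D. Thilikos, S. Wiederrecht. Catching rats in H-minor-free graphs. arXiv:2506.22857.
- [GSW25] M. Gorsky, M. Seweryn, S. Wiederrecht. Polynomial bounds for the graph minor structure theorem. arXiv:2504.02532.
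- [Haj26] M. Hajiaghayi. A polynomial-time sixth-power excluded grid theorem. arXiv:2611.16755.
- [HRG22] B. Haeupler, H. Räcke, M. Ghaffari. Hop-constrained expander decompositions, oblivious routing, and distributed universal optimality. *STOC*, 2022.
- [KKOV07] R. Khandekar, S. Khot, L. Orecchia, N. Vishnoi. On a cut-matching game for the sparsest cut problem. Technical report, 2007.
- [KL12] T. Kwok, L. Lau. Finding small sparse cuts by random walk. *RANDOM*, 2012.
- [KN21] M. Krivelevich, R. Nenadov. Complete minors in graphs without sparse cuts. *IMRN*, 2021.
- [KRV09] R. Khandekar, S. Rao, U. Vazirani. Graph partitioning using single commodity flows. *J. ACM*, 2009.
- [KT02] J. Kleinberg, É. Tardos. Approximation algorithms for classification problems with pairwise relationships. *J. ACM*, 2002.
- [LS90] L. Lovász, M. Simonovits. The mixing rate of Markov chains, an isoperimetric inequality, and computing the volume. *FOCS*, 1990.
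- [Mon15] R. Montgomery. Logarithmically small minors and topological minors. *J. LMS*, 2015.
- [PRS94] S. Plotkin, S. Rao, W. Smith. Shallow excluded minors and improved graph decompositions. *SODA*, 1994.
- [RS86] N. Robertson, P. Seymour. Graph minors V. Excluding a planar graph. *JCTB*, 1986.
- [RST94] N. Robertson, P. Seymour, R. Thomas. Quickly excluding a planar graph. *JCTB*, 1994.
- [RZ10] S. Rao, S. Zhou. Edge disjoint paths in moderately connected graphs. *SIAM J. Comput.*, 2010.
- [ST93] P. Seymour, R. Thomas. Graph searching and a min-max theorem for tree-width. *JCTB*, 1993.

## A Proofs Omitted from Section 2

### A.1 Proof of Lemma 2.1

Let $\phi(d)=d-\alpha d/\log(4+d)$. Among coarsenings into admissible sets of size at most $S$, minimize $\sum\phi(|\partial U|)$. We may take the sets connected, since $\phi$ is superadditive.

The slope of $\phi$ lies in $[1-\alpha,1]$. Comparing with the merged cell gives (2) and (3).

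Suppose a cell of size $d$ is split by $e\le a/5$ edges, where $a\le d/2$ is the number of its boundary edges on one side. Both new sizes are at most $d$. The potential changes by at most $2e-\Omega(\alpha a/\log^2(4+d))$. This gives (1). ∎

### A.2 Proof of Lemma 2.2

Take an edge-minimal subgraph that preserves the minimum cut value of every bipartition of $T$. Every edge lies in such a minimum cut.

Suppose a terminal-free set $B$ contains most of $Y$ and has $|\partial B|\le z<|Y|/(10\Lambda)$. Choose $B$ inclusion-minimal. It contains an edge, so some minimum terminal cut splits it into nonempty sets $B_1,B_2$.

Moving $B_1$ or $B_2$ across the cut cannot improve it. Hence both have boundary at most $z$. By linkedness, one of them contains most of $Y$, a contradiction.

It follows that $|Y|\le\Lambda^{O(1)}|T|$. Now suppose a cut of $x$ edges separates most of $T$ from most of $Y$. Remove the at most $\Lambda x$ terminals from the side of $Y$. The preceding argument gives $|Y|\le\Lambda^{O(1)}x$. So $T\cup Y$ is $\Lambda^{-O(1)}$-linked. ∎

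### A.3 Proof of Lemma 2.3

Maintain a partial model, a discarded set $A$, and the set $U$ of other vertices. The invariant is that the edges between $A$ and $U$ weigh at most $\psi\operatorname{vol}(A)/2$.

Discard any subset of $U$ of volume at most $N/2$ whose boundary in $U$ is below $\psi/2$ times its volume. Discard any branch set with no neighbor in $U$. If neither step applies, $U$ has diameter $O(\psi^{-1}\log N)$. We then add a missing branch set by joining at most three vertices of $U$.

If $\operatorname{vol}A$ ever reached $N/4$, the first such $A$ would give a balanced cut of weight below $\psi N$. So the model is completed. ∎

### A.4 Proofs of Lemma 2.4 and Corollary 2.5

We use the confluent flow theorem [CKL+07]. If vertex weights can be sent to $n$ sinks with vertex congestion $\tau$, then they can be covered by disjoint trees rooted at the sinks, each of weight at most $\tau(1+\ln n)$.

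Put $\tau=\sigma/\Lambda^{C/2}$. The *absorbers* are the rows and columns in (1), and the branch sets in (2). Process the flow gradually. Stop each path at the first absorber that has received less than $\tau$, or at its marker if there is none.

At most $n/\Lambda^{C/2}$ absorbers fill up, and each absorber receives at most $2\tau$. No path passes through an absorber that never fills.

(1) Take $C\Lambda$ disjoint squares along the diagonal, in the lower half of the grid. The rows and columns of one square receive at most a $1/\Lambda$ fraction of the flow. Drop that flow. The unfilled rows and columns form a grid inside the square, and no remaining path meets it.

Continue the remaining flow outside the square, with congestion $O(\tau)$, to the branch sets directly above this grid. Apply the confluent flow theorem. Finally, merge consecutive trees along the first row until each has weight between $\sigma$ and $3\sigma$.

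(2) Remove the filled branch sets. Then repeatedly remove those with fewer than $r/2$ remaining neighbors. By the mixing lemma, this at most doubles the number removed. By expansion, the flow at removed sets can be continued to the remaining ones with congestion $\tau\Lambda^{O(1)}$. Contract the remaining sets and apply the confluent flow theorem.

(3) Put $\kappa=\Lambda^{-2}$. Make each core vertex a *routing vertex* with probability $\kappa$, a port with probability $\kappa^3$, and a spare port with probability $\kappa^3$. Merge every other vertex into a random adjacent non-spare port. Assign each routing vertex to a random adjacent port, so that each port receives $\Theta(\kappa^{-2})$ of them.

For each required edge, pick random routing vertices assigned to its two ports. Join them by a random walk of length $C\log n$ in the routing part, conditioned on its ends. By (F7), the expected load on a vertex is $O(\kappa^2\log n)$. Each walk therefore meets $O(\kappa^2\log^2n)<1/10$ others in expectation. The local lemma gives disjoint walks.

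For Corollary 2.5, apply (3) with unit weights on the terminals involved. Each port of the switch contains $\Lambda^{O(1)}$ of them. By Hall's theorem, most blocks keep $q/\Lambda^{O(1)}$ terminals, all in distinct ports, and a $\Lambda^{-O(1)}$ fraction of the prescribed terminals lie in further distinct ports. Join them through the switch. ∎
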